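\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{rem}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\cof}{\operatorname{cof}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dd}{\,{\rm d}}
\newcommand{\Ob}{\overline\Omega}
\newcommand{\MA}{\mathsf m}
\newcommand{\Id}{{\rm Id}}

\begin{document}
\title{Harmonic coordinates for resistor network inversion: convergence to the continuum and characterization of the data}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the continuum limit of the inverse problem for planar resistor networks. Let $\sigma$ be a bounded measurable, uniformly elliptic, possibly anisotropic conductivity in the disk. Let $N_n$ be any planar networks whose boundary responses tend to the Dirichlet-to-Neumann (DtN) map of $\sigma$, for instance networks fitted to measurements on $n$ electrodes. We prove that $N_n$, drawn by means of its response to the harmonic polynomials of degree one, converges to $\sigma$ written in the corresponding coordinates. Nothing is assumed on the graphs or on the conductances, and $\det\sigma$ is recovered from the areas of explicit polygons. The proof combines a local version of the first P\'olya-Szeg\"o tensor with a theorem of Gleason-Kahane-\.Zelazko type for the conductivity equation. As a consequence, we show that the determinant inequalities of Ingerman and Morrow describe the closure of the set of planar DtN maps, and we give two further conditions that single out the DtN maps themselves.
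\end{abstract}

\section{Introduction}

Let $\Omega$ be the unit disk of $\mathbb R^2=\mathbb C$ and let $\Gamma$ be its boundary. By a \emph{conductivity} we mean a measurable field $\sigma$ of symmetric matrices on $\Omega$ such that $K^{-1}\leqslant\sigma\leqslant K$ for some $K\geqslant1$. A real voltage $f\in C^\infty(\Gamma)$ generates the potential $u^f$ given by
\begin{subequations}\label{eq:pb}
\begin{alignat}{3}
\nabla\cdot(\sigma\nabla u^f)&=0&\quad&\text{in }\Omega,\\
u^f&=f&&\text{on }\Gamma,
\end{alignat}
\end{subequations}
and dissipates the power $\Lambda_\sigma(f):=\int_\Omega\sigma\nabla u^f\cdot\nabla u^f\dd x$. We identify this quadratic form with the Dirichlet-to-Neumann (DtN) map. It is the datum of Calder\'on's problem \cite{Cal}.

This problem has a discrete counterpart. A \emph{network} $N$ is a finite graph drawn without crossings in $\Ob$, with a conductance $c_e>0$ on each edge $e$. The vertices on $\Gamma$ are the \emph{boundary nodes}, and every component of the graph must contain one. Writing $\nabla_eu:=u(y)-u(x)$ for an edge $e$ from $x$ to $y$, we set
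$$
Q_N(f):=\min\Big\{\sum_ec_e(\nabla_eu)^2\ :\ u=f\text{ at the boundary nodes}\Big\},
$$
and we denote the minimizer by $u_N^f$. A network with a given response can be computed by finitely many algebraic operations. It is therefore natural to measure $\Lambda_\sigma$ on $n$ electrodes, to fit a network $N_n$ to the measurements, and to let $n$ grow. However, the fit does not say where the interior vertices are, and it gives no bound on the conductances. The question we address is: \emph{if $Q_{N_n}\to\Lambda_\sigma$, do the networks converge to $\sigma$, and how can $\sigma$ be read from them?} Throughout, convergence of forms means convergence for each $f\in C^\infty(\Gamma)$.

\begin{rem}\label{rem:stream}
Let $\perp$ denote the rotation by $\pi/2$. The stream function $v^f$ is defined by $\nabla v^f=(\sigma\nabla u^f)^\perp$ and $\int_\Gamma v^f=0$. Its tangential derivative on $\Gamma$ is the measured current, so the data determine the boundary values of the complex potential $F^f:=u^f+iv^f$. By Meyers' theorem \cite{Mey}, Problem \eqref{eq:pb} is well-posed in $W^{1,q}(\Omega)$ for all $q>2$ close enough to $2$. In particular, $F^f$ is H\"older continuous on $\Ob$.
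\end{rem}

Uniqueness is well understood for both problems. Astala and P\"aiv\"arinta \cite{AP} proved it for scalar conductivities, and with Lassas \cite{ALP} for anisotropic ones, up to a change of variables. According to the recent preprint \cite{OAI}, it fails at this regularity in dimension three. For networks, uniqueness on critical graphs, reconstruction and characterization of the data are due to Curtis, Ingerman and Morrow \cite{CIM} and to Colin de Verdi\`ere, Gitler and Vertigan \cite{CGV}.

Much less is known on the passage from one problem to the other. Ingerman and Morrow \cite{IM} showed that the kernel of a DtN map satisfies the same determinant inequalities as the response of a network. On this basis, Borcea, Druskin and Guevara Vasquez \cite{BDG} developed an inversion method that places the fitted network on a precomputed grid (see the survey \cite{BDGM}). Convergence was proved in a one-dimensional setting by Borcea, Druskin and Knizhnerman \cite{BDK}. To our knowledge, the convergence of fitted networks has remained open for genuinely two-dimensional media, even smooth ones. The stability theorems in weak topologies \cite{AC,FKR} do not apply, because they require a common ellipticity bound.

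The characterization of the data is in a similar state. Ingerman \cite{Ing} obtained a converse of \cite{IM} for rotation invariant media, where Krein's theory of strings \cite{KK} is available. The case $\det\sigma=1$ has been treated by complex analysis \cite{Sha,BK}, and criteria of a different nature, for regular coefficients, come from inverse scattering \cite{Nov}. We know of no converse of \cite{IM} without symmetry.

A related result is the explicit reconstruction of a cavity by Munnier and Ramdani \cite{MR}. They first remove the outer boundary by a factorization of the DtN map. This leaves the free space responses to the harmonic polynomials, encoded in the generalized P\'olya-Szeg\"o tensors (GPST). They then observe that \emph{the polynomials of degree one already carry the geometry}: their responses give the Riemann map $\phi(w)=a_1w+a_0+\cdots$ of the exterior of the cavity. One can read this as follows. With $w=\phi^{-1}(z)$, the response to $z$ is $a_0+a_1(w-1/\bar w)$, which is one-to-one outside the cavity and sends the cavity to its conformal center $a_0$. The associated stream functions form the map $a_1(w+1/\bar w)$, which omits a disk of area $4\pi a_1^2$.

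A similar picture holds when the unknown geometry is that of a network. The response to $z$ gives the positions of the vertices, and the areas omitted by the stream functions give the conductivity. The free space responses of higher degree serve to show that, in the limit, a point of the network behaves like a single point of $\Ob$ (Theorem~\ref{thm:GKZ}). This leads to a \emph{convergent reconstruction formula for every conductivity and every sequence of networks whose responses converge to its DtN map} (Theorem~\ref{thm:main}). We deduce a stability result with no a priori bound on the competing medium (Theorem~\ref{thm:stab}), and a characterization of the set of DtN maps and of its closure (Theorems~\ref{thm:closure} and~\ref{thm:range}).

Several of our tools have been used for related purposes. Divergence free conductivities appear in \cite{AC}. Desbrun, Donaldson and Owhadi \cite{DDO} described conductivities by convex functions in harmonic coordinates, and based a numerical inversion method on this description. Basok, Chelkak, Laslier and Russkikh \cite{BCLR} proved that discrete harmonic functions converge, provided the convex functions attached to the networks converge to a uniformly convex limit. Here this bulk convergence is a conclusion, drawn from boundary data alone.

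The convergence we obtain is weak convergence of measures, and we give no rate. Our grid depends on the data, so we make no claim about the fixed grids of \cite{BDG}. We report no numerical experiments.

Section~\ref{sec:form} puts networks and conductivities in a common framework. The reconstruction formula and its stability are established in Section~\ref{sec:rec}, and the data are characterized in Section~\ref{sec:char}. Section~\ref{sec:alg} deals with electrode measurements.

\section{Formulation in harmonic coordinates}\label{sec:form}

\subsection{Background on planar networks}

We write $Q(f,g)$ for the polarization of a quadratic form $Q$. If $N$ has boundary nodes $\zeta_1,\dots,\zeta_n$, then
$$
Q_N(f)=\sum_{i,j}M_{ij}f(\zeta_i)f(\zeta_j)=\sum_{i<j}c_{ij}\big(f(\zeta_i)-f(\zeta_j)\big)^2,\qquad c_{ij}=-M_{ij}\geqslant0,
$$
where $M$ is the response matrix. We call $N$ \emph{triangulated} if its graph is the $1$-skeleton of a simplicial triangulation of $\Ob$. We shall use two classical theorems.
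\begin{itemize}
\item[(N1)] (\cite{CIM,CGV}) A symmetric matrix $M$ with zero row sums is the response matrix of a network if and only if $(-1)^m\det(M_{i_aj_b})_{a,b\leqslant m}\geqslant0$ whenever $i_1,\dots,i_m,j_m,\dots,j_1$ are distinct and in circular order.
\item[(N2)] (\cite{Tut,Flo}) Send the boundary nodes of a triangulated network, in order, to the corners of a strictly convex polygon. Extend this map harmonically to the other vertices and affinely to the triangles. The result is a homeomorphism onto the polygon.
\end{itemize}

\begin{definition}\label{def:adm}
A quadratic form $Q$ on $C^\infty(\Gamma)$ is admissible if
\begin{equation}\label{eq:rho}
Q(f)=\iint_{\Gamma\times\Gamma}\frac{(f(x)-f(y))^2}{|x-y|^2}\dd\rho(x,y)
\end{equation}
for a finite symmetric measure $\rho\geqslant0$, the integrand being $f'(x)^2$ on the diagonal, and if
\begin{equation}\label{eq:minors}
(-1)^m\det\big(Q(\chi_a,\psi_b)\big)_{a,b\leqslant m}\geqslant0
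\end{equation}
whenever $\chi_1,\dots,\chi_m,\psi_m,\dots,\psi_1$ are nonnegative and supported in disjoint closed arcs placed in this circular order.
\end{definition}

The mass of $\rho$ is $Q(x_1)+Q(x_2)$. Hence a limit of admissible forms is admissible. Moreover, the convergence of admissible forms can be tested on a countable $C^1$-dense set of voltages, which justifies the diagonal arguments below. By (N1) and multilinearity, $Q_N$ is admissible, with
$$
\rho_N:=\tfrac12\sum_{i\neq j}c_{ij}|\zeta_i-\zeta_j|^2\,\delta_{(\zeta_i,\zeta_j)}.
$$
The next statement rests on (N1) and on \cite{IM}. It is proved in the Appendix.

\begin{prop}\label{prop:adm}
A form is admissible if and only if it is a limit of forms $Q_N$. For every conductivity $\sigma$, the form $\Lambda_\sigma$ is admissible and is a limit of DtN maps of smooth scalar conductivities. No measure $\rho$ representing $\Lambda_\sigma$ charges the diagonal.
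\end{prop}

\subsection{The local P\'olya-Szeg\"o tensor}

The matrix $(Q(x_i,x_j))_{i,j\leqslant2}$ is the analogue in $\Omega$ of the first P\'olya-Szeg\"o tensor. We spread it over $\Ob$, using the responses to $x_1$ and $x_2$ as coordinates.

For a conductivity $\sigma$, set $U:=(u^{x_1},u^{x_2})$ and $V:=(-v^{x_2},v^{x_1})$. The definition of the stream functions then reads
\begin{equation}\label{eq:UV}
\cof DV=DU\,\sigma .
\end{equation}
By a theorem of Alessandrini and Nesi \cite{AN}, $U$ is a homeomorphism of $\Ob$ and $\det DU>0$ almost everywhere. For a network, set $U_N:=(u_N^{x_1},u_N^{x_2})$. For an edge $e$ from $x$ to $y$, let $d_e:=\nabla_eU_N$, and let $\nu_e$ be the uniform probability measure on the segment $[U_N(x),U_N(y)]$.

\begin{definition}
The local P\'olya-Szeg\"o tensors of $\sigma$ and $N$ are the matrix valued measures
$$
A_\sigma:=U_\#\big(DU\sigma DU^T\dd x\big)=\frac{DU\sigma DU^T}{\det DU}\circ U^{-1}\dd p,
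\qquad
A_N:=\sum_ec_e\,d_e\otimes d_e\;\nu_e .
$$
We denote by $\mathcal M$ the set of finite measures $A$ on $\Ob$, with values in the nonnegative symmetric matrices, such that
\begin{equation}\label{eq:M}
\int_{\Ob}D\xi:{\rm d}A=0\qquad\text{for all }\xi\in C^1(\Ob;\mathbb R^2)\text{ vanishing on }\Gamma .
\end{equation}
For $A\in\mathcal M$, we set $E_A(\varphi,\psi):=\int_{\Ob}\nabla\varphi\cdot{\rm d}A\,\nabla\psi$ and
$$
Q_A(f):=\inf\big\{E_A(\varphi,\varphi)\ :\ \varphi\in C^\infty(\Ob),\ \varphi|_\Gamma=f\big\}.
$$
\end{definition}

Thus $A_\sigma$ is the conductivity $\sigma$ after the change of variables $U$, which fixes $\Gamma$. Testing the equations for $U$ and $U_N$ against $\xi\circ U$ and $\xi\circ U_N$ shows that $A_\sigma$ and $A_N$ belong to $\mathcal M$. Their total masses are the matrices $(\Lambda_\sigma(x_i,x_j))$ and $(Q_N(x_i,x_j))$. Likewise, \eqref{eq:M} gives $A_{ii}(\Ob)=Q_A(x_i)$.

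By a cutoff argument, \eqref{eq:M} means that $\nabla\cdot A=0$ in $\Omega$ and that the part of $A$ carried by $\Gamma$ is tangential. We equip $\mathcal M$ with weak convergence against $C(\Ob)$, which is induced by the bounded Lipschitz distance $\mathsf d$. Subsets of bounded mass are relatively compact in $\mathcal M$.

Since $A$ is symmetric, nonnegative and divergence free, we have $A=\cof D^2\Phi$ in $\Omega$ for a convex function $\Phi$, unique up to an affine function. We call $\Phi$ the \emph{potential} of $A$, and we denote by $\MA(A)$ its Monge-Amp\`ere measure $E\mapsto|\partial\Phi(E)|$. If $A_n\to A$, suitably normalized potentials converge locally uniformly, so that $\MA(A_n)\to\MA(A)$ vaguely in $\Omega$ (see \cite{Fig}).

For $\psi\in C_c^\infty(\Omega)$, a change of variables and an integration by parts give
\begin{equation}\label{eq:vA}
\int_\Omega(v^{x_i}\circ U^{-1})\dd\psi\wedge{\rm d}p_j=\int_\Omega(\psi\circ U)\dd u^{x_j}\wedge{\rm d}v^{x_i}=\int_\Omega\psi\dd(A_\sigma)_{ij}.
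\end{equation}
Hence the potential of $A_\sigma$ can be normalized so that $\nabla\Phi=V\circ U^{-1}$. The gradient of a convex function takes almost every value at most once. The area formula for $V$ and $U$, together with \eqref{eq:UV}, therefore yields
\begin{equation}\label{eq:MAsigma}
\MA(A_\sigma)=(\det\sigma)\circ U^{-1}\dd p .
\end{equation}
For a network, $\Phi$ is the piecewise affine Maxwell-Cremona lift. When $U_N$ draws $N$ without degeneracy, as in (N2), the measure $\MA(A_N)$ has one atom at each interior vertex. Its mass is the area of the convex polygon whose sides are the vectors $c_ed_e$ issued from this vertex.

\subsection{Passage to the limit in the direct problem}

\begin{lemma}\label{lem:tri}
Let $N$ be a network and $\varepsilon>0$. There is a triangulated network $N'$, containing the vertices of $N$ and with consecutive boundary nodes less than $\varepsilon$ apart, such that $\mathsf d(A_N,A_{N'})\leqslant\varepsilon$ and, for all $f$,
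$$
|Q_N(f)-Q_{N'}(f)|\leqslant\varepsilon\|f\|_\infty^2,\qquad|u_N^f-u_{N'}^f|\leqslant\varepsilon\|f\|_\infty\ \text{ on the vertices of }N.
$$
\end{lemma}
\begin{proof}
Delete the loops and push the edges off $\Gamma$. Replacing an edge by $m$ edges in series, of conductance $mc_e$, changes neither $Q_N$, nor $A_N$, nor the potentials. After such subdivisions, the graph is part of a simplicial triangulation of $\Ob$ with boundary nodes as dense as we wish. Give the new edges the conductance $t$. All potentials are bounded by $\|f\|_\infty$, and the Dirichlet problem on the old edges is uniquely solvable. The three errors thus tend to $0$ with $t$.
\end{proof}

By (N2), we identify a triangulated network with its image under $U_N$, which is a triangulation of a polygon inscribed in $\Gamma$. We extend $u_N^f$ affinely to the triangles, so that $u_N^{x_i}(p)=p_i$. The following estimate is a discrete version of Rad\'o's gradient bound for saddle surfaces.

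\begin{lemma}\label{lem:lip}
There is an absolute constant $C$ such that $|\nabla u_N^f|\leqslant C\|f\|_{C^2}$ for every triangulated network.
\end{lemma}
\begin{proof}
There is $\varepsilon_0>0$ such that $\zeta\mapsto\zeta+f(\zeta)a$ is a positively oriented, strictly convex Jordan curve whenever $\|f\|_{C^2}\leqslant\varepsilon_0$ and $|a|=1$. By (N2), $p\mapsto p+u_N^f(p)a$ is then an orientation preserving homeomorphism. Its Jacobian $1+a\cdot\nabla u_N^f$ is thus positive on every triangle. As $a$ is arbitrary, $|\nabla u_N^f|<1$. The claim follows by homogeneity.
\end{proof}

\begin{prop}\label{prop:direct}
If $A_{N_n}\to A$, then $Q_{N_n}\to Q_A$.
\end{prop}
\begin{proof}
By Lemma~\ref{lem:tri}, we may assume that the networks are triangulated and that their boundary nodes become dense. Fix $f$, and extend $u_n:=u_{N_n}^f$ to $\Ob$ with the same Lipschitz constant. Along a subsequence, $Q_{N_n}(f)$ tends to a number $\kappa$, and $u_n$ tends uniformly to a Lipschitz function $u$ with trace $f$. It suffices to show that $\kappa=Q_A(f)$.

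Let $\mathcal C$ be the affine space of smooth functions with trace $f$, and let $\varphi,\psi\in\mathcal C$. The field $(u_n-\varphi)\nabla\psi$ vanishes at the boundary nodes, so
$$
\sum_ec_e\,d_e\cdot\nabla_e\big((u_n-\varphi)\nabla\psi\big)=0 .
$$
Write each term as the integral of a derivative along $e$, on which $u_n$ is affine. Since $\sum_ec_e\nabla_eu_n\nabla_e\psi=Q_{N_n}(f)$, we obtain
$$
Q_{N_n}(f)-E_{A_{N_n}}(\varphi,\psi)+\int(u_n-\varphi)\,D^2\psi:{\rm d}A_{N_n}=0 .
$$
In the limit,
\begin{equation}\label{eq:lim}
E_A(\varphi,\psi)=\kappa+\int(u-\varphi)\,D^2\psi:{\rm d}A .
\end{equation}
There are $\varphi_j\in\mathcal C$ with uniformly bounded gradients that tend to $u$ uniformly. To get them, subtract from $u$ an element of $\mathcal C$, extend by zero, shrink the support by a dilation, mollify, and add the element back. A subsequence of $\nabla\varphi_j$ converges weakly to some $\xi$ in the Hilbert space $L^2(A)$, and $\xi$ lies in the closure of the affine space $\nabla\mathcal C$. By \eqref{eq:lim}, $\langle\xi,\nabla\psi\rangle=\kappa$ for all $\psi\in\mathcal C$. Hence $\|\xi\|^2=\kappa$, and $\xi$ is the element of least norm in this closure. This means that $Q_A(f)=\kappa$.
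\end{proof}

\section{The reconstruction formula}\label{sec:rec}

Let $\mathcal H_\sigma$ be the real vector space of functions $F=u+iv$ that satisfy $\nabla v=(\sigma\nabla u)^\perp$ and belong to $W^{1,q}(\Omega)$ for some $q>2$. We give it the norm of $C(\Ob)$. By Meyers' theorem, the functions $F^f+ic$, with $f$ a trigonometric polynomial and $c\in\mathbb R$, are dense in $\mathcal H_\sigma$.

\subsection{Harmonic polynomials and exponential solutions}

In this subsection $\sigma$ is scalar. We extend it by $1$ and set $\mu:=(1-\sigma)/(1+\sigma)$. The equation defining $\mathcal H_\sigma$ becomes $\bar\partial F=\mu\,\overline{\partial F}$.

As in \cite{MR}, we pass from boundary voltages to incident fields in free space. Let $\mathscr C$ and $\mathscr S$ be the Cauchy and Beurling transforms, and let $q>2$ be such that $\|\mu\|_\infty\|\mathscr S\|_{L^q\to L^q}<1$. For a holomorphic function $H\in W^{1,q}(\Omega)$, set
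\begin{equation}\label{eq:T}
\mathsf TH:=H+\mathscr Ch,\qquad\text{where }h\in L^q(\Omega)\text{ solves }h=\mu\,\overline{H'+\mathscr Sh}.
\end{equation}
The operator $\mathsf T$ is real linear and bounded in $W^{1,q}(\Omega)$. Every solution $F\in W^{1,q}(\Omega)$ factors as $F=\mathsf TH$, with $H=F-\mathscr C(1_\Omega\bar\partial F)$. Consequently, the responses $\mathsf T(cz^m)$, for $c\in\mathbb C$ and $m\geqslant0$, span a dense subspace of $\mathcal H_\sigma$. Up to normalization, their Laurent coefficients outside $\Omega$ are the GPST of $\sigma$.

We need a generating family for these responses that has no zeros. It is provided by the following results.

\begin{theorem}[Astala and P\"aiv\"arinta {\cite[Sections 4--8]{AP}}]\label{thm:AP}
For $k\in\mathbb C$ and $|\lambda|=1$, the equation $\bar\partial G=\lambda\mu\overline{\partial G}$ has a unique solution $G_{\lambda\mu}(\cdot,k)\in W^{1,q}_{\rm loc}(\mathbb C)$ of the form $e^{ikz}(1+O(1/z))$. It has no zero, it equals $1$ for $k=0$, and
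\begin{equation}\label{eq:growth}
\log|G_{\lambda\mu}(z,k)|=\Re(ikz)+o(|k|)\quad\text{as }k\to\infty,\text{ uniformly in }z\text{ and }\lambda .
\end{equation}
The functions $w_\pm:=\Re G_{\pm\mu}+i\Im G_{\mp\mu}$ are continuous on $\mathbb C\times\mathbb C$ and satisfy
\begin{equation}\label{eq:dbar}
\partial_{\bar k}w_\pm(z,k)=\tau_\pm(k)\,\overline{w_\pm(z,k)},\qquad|\tau_\pm|\leqslant1 .
\end{equation}
They have continuous logarithms $L_\pm$ with $L_\pm(z,0)=0$. The difference $L_\pm(z,k)-ikz$ is $o(|k|)$ as $k\to\infty$ for fixed $z$, and is bounded in $z$ for fixed $k$.
\end{theorem}

For $\theta\in\mathbb R$, define $E_{\theta,k}\in\mathcal H_\sigma$ by
\begin{equation}\label{eq:E}
E_{\theta,k}:=\cos\theta\,G_\mu+i\sin\theta\,G_{-\mu}=\Re(e^{i\theta}w_+)+i\Im(e^{i\theta}w_-).
\end{equation}
By uniqueness, $E_{\theta,k}=e^{i\theta}G_{\lambda\mu}$ with $\lambda=e^{-2i\theta}$. In particular, $E_{\theta,k}$ has no zero.

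\begin{lemma}\label{lem:dense}
The functions $E_{\theta,k}$ span a dense subspace of $\mathcal H_\sigma$.
\end{lemma}
\begin{proof}
Let $J$ be a bounded real functional that annihilates them. Write $J(\mathsf T(cz^j))=\Re(cJ_j)$, so that $|J_j|\leqslant C(j+1)$. Outside $\Omega$ we have $E_{\theta,k}=e^{i\theta}e^{ikz}\sum_{l\geqslant0}b_lz^{-l}$, where $b_0=1$ and, for $|k|\leqslant1$, $|b_l|\leqslant C$. Moreover $E_{\theta,k}=\mathsf TH$, where $H=\sum_{j\geqslant0}H_jz^j$ is the regular part of this Laurent series. Its coefficients are
$$
H_j=e^{i\theta}\sum_{l\geqslant0}b_l\frac{(ik)^{j+l}}{(j+l)!}=\frac{e^{i\theta}(ik)^j+O(|k|^{j+1})}{j!}.
$$
If $m$ were the least index with $J_m\neq0$, we would get
$$
0=J(E_{\theta,k})=\frac{1}{m!}\Re\big(e^{i\theta}(ik)^mJ_m\big)+O(|k|^{m+1})
$$
uniformly in $\theta$, which is impossible for small $k\neq0$. So all the $J_j$ vanish, and $J=0$.
\end{proof}

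\subsection{Recognizing the points of the domain}

The theorem of Gleason, Kahane and \.Zelazko \cite{Gle,KZ} says that a linear functional on a complex Banach algebra is multiplicative if it sends each element into its spectrum. The space $\mathcal H_\sigma$ is neither an algebra nor a complex vector space, but an analogous statement holds in it.

\begin{theorem}\label{thm:GKZ}
Let $\sigma$ be a conductivity, and let $\ell:\mathcal H_\sigma\to\mathbb C$ be a real linear map such that $\ell(F)\in F(\Ob)$ for all $F$. Then there is $z_0\in\Ob$ such that $\ell(F)=F(z_0)$ for all $F$.
\end{theorem}

It rests on a Liouville theorem for \eqref{eq:dbar}. The last step of the proof is the degree argument of \cite[Section 8]{AP}, where both solutions have known asymptotics. The first two steps supply the asymptotics that are missing here.

\begin{lemma}\label{lem:liouville}
Let $\sigma$ be scalar, and let $(\tau,w,L)$ be one of the triples $(\tau_\pm,w_\pm,L_\pm)$. Let $W$ be a continuous solution of $\partial_{\bar k}W=\tau\overline W$ in $\mathbb C$, without zeros, such that $W(0)=1$ and $\log|W(k)|\leqslant|k|+o(|k|)$. Then $W=w(z_0,\cdot)$ for some $z_0\in\Ob$.
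\end{lemma}
\begin{proof}
Let $\eta$ be the continuous logarithm of $W$ with $\eta(0)=0$. It belongs to $W^{1,q}_{\rm loc}$ for all finite $q$, and it solves $\partial_{\bar k}\eta=\tau e^{-2i\Im\eta}$. The function $L(z,\cdot)+c$ solves the same equation for all $z\in\mathbb C$ and $c\in\mathbb R+i\pi\mathbb Z$. The difference
$$
D_{z,c}:=\eta-L(z,\cdot)-c
$$
thus satisfies $|\partial_{\bar k}D_{z,c}|\leqslant2|D_{z,c}|$. By the similarity principle, on each disk it is a holomorphic function times the exponential of a continuous function. Its winding number along a circle on which it does not vanish is therefore the number of its zeros inside, counted with positive multiplicities.

\emph{Step 1: rescaling.} Set $\eta_t(k):=\eta(tk)/t$. Then $\eta_t(0)=0$, $|\partial_{\bar k}\eta_t|\leqslant1$, and $\Re\eta_t\leqslant|k|+o(1)$ locally uniformly as $t\to\infty$. On a fixed disk, write $\eta_t$ as the Cauchy transform of $\partial_{\bar k}\eta_t$ plus a holomorphic function. The first terms are bounded and equicontinuous. The second are bounded at $0$ and have real parts bounded above, so they form a normal family. Along a sequence $t\to\infty$, which we now fix, $\eta_t$ thus converges locally uniformly to a function $g$ with
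$$
g(0)=0,\qquad|\partial_{\bar k}g|\leqslant1,\qquad\Re g\leqslant|k|.
$$

\emph{Step 2: the limit is linear.} Since $g\in W^{1,q}_{\rm loc}$ with $q>2$, it is differentiable almost everywhere. Suppose that $\partial_{\bar k}g(k_0)\neq0$ at a point of differentiability. Define $z$ and $c$ by $iz=\partial_kg(k_0)$ and $c=g(k_0)-izk_0$. Then $g(k)-izk-c$ has winding number $-1$ along a small circle centered at $k_0$. Choose $c_t\in\mathbb R+i\pi\mathbb Z$ with $c_t/t\to c$. By Theorem~\ref{thm:AP},
$$
t^{-1}D_{z,c_t}(tk)\longrightarrow g(k)-izk-c
$$
uniformly on this circle. For large $t$, the function $D_{z,c_t}$ would have a negative winding number, which is excluded. Hence $g$ is entire, and the bound on $\Re g$ gives $g(k)=iz_0k$ with $|z_0|\leqslant1$.

\emph{Step 3: conclusion.} Let $z\neq z_0$. For large $t$ in our sequence, $D_{z,0}$ has winding number $1$ along $|k|=t$. So its only zero is $k=0$. Now fix $k\neq0$. The map $z\mapsto L(z,k)$ is a bounded continuous perturbation of $ikz$, hence is onto. There is thus $z$ with $D_{z,0}(k)=0$, and necessarily $z=z_0$. Therefore $\eta=L(z_0,\cdot)$.
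\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:GKZ}]
A quasiconformal homeomorphism of $\Ob$ transforms $\sigma$ into a scalar conductivity. By the higher integrability of its gradient, composition with it or with its inverse preserves $\bigcup_{q>2}W^{1,q}(\Omega)$ (see \cite{AIM}). We may therefore assume that $\sigma$ is scalar.

We have $\Re\ell(F)\leqslant\max\Re F$ and $\Im\ell(F)\leqslant\max\Im F$. By the Hahn-Banach theorem, there are probability measures $\alpha_\pm$ on $\Ob$ such that
$$
\ell(F)=\int\Re F\dd\alpha_++i\int\Im F\dd\alpha_- .
$$
Set $W_\pm(k):=\int w_\pm(z,k)\dd\alpha_\pm(z)$. These functions solve \eqref{eq:dbar} and equal $1$ at $k=0$. Since $|w_\pm|\leqslant\max_\theta|E_{\theta,k}|$, \eqref{eq:growth} gives $\log|W_\pm|\leqslant|k|+o(|k|)$. By \eqref{eq:E},
$$
\ell(E_{\theta,k})=\Re\big(e^{i\theta}W_+(k)\big)+i\Im\big(e^{i\theta}W_-(k)\big).
$$
The left-hand side is a value of $E_{\theta,k}$, so it never vanishes. The right-hand side is a real linear function of $e^{i\theta}$ with determinant $\Re(W_+\overline{W_-})$. By continuity from $k=0$,
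\begin{equation}\label{eq:pos}
\Re\big(W_+\overline{W_-}\big)>0\qquad\text{in }\mathbb C .
\end{equation}
In particular $W_\pm$ have no zeros, and Lemma~\ref{lem:liouville} gives $W_\pm=w_\pm(z_\pm,\cdot)$ with $z_\pm\in\Ob$. By \eqref{eq:pos}, $|\Im(L_+(z_+,k)-L_-(z_-,k))|<\pi/2$ for all $k$. Letting $k\to\infty$, we find $z_+=z_-=:z_0$. Thus $\ell(E_{\theta,k})=E_{\theta,k}(z_0)$ for all $\theta$ and $k$, and Lemma~\ref{lem:dense} concludes the proof.
\end{proof}

\subsection{From the networks to the conductivity}

\begin{theorem}\label{thm:main}
Let $\sigma$ be a conductivity, and let $N_n$ be any networks such that $Q_{N_n}\to\Lambda_\sigma$. Then
\begin{subequations}\label{eq:main}
\begin{alignat}{2}
A_{N_n}=\sum_ec_e\,d_e\otimes d_e\;\nu_e&\longrightarrow\frac{DU\sigma DU^T}{\det DU}\circ U^{-1}\dd p&\quad&\text{weakly on }\Ob,\label{eq:mainA}\\
\MA(A_{N_n})&\longrightarrow(\det\sigma)\circ U^{-1}\dd p&&\text{vaguely in }\Omega.\label{eq:mainM}
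\end{alignat}
Moreover, place each vertex $x$ of $N_n$ at $z_n(x):=U^{-1}(U_{N_n}(x))$. For every $f\in C^\infty(\Gamma)$, the potentials and the power densities converge:
\begin{gather}
\max_x\big|u^f_{N_n}(x)-u^f(z_n(x))\big|\longrightarrow0,\label{eq:mainu}\\
\sum_ec_e(\nabla_eu^f_{N_n})^2\,(U^{-1})_\#\nu_e\longrightarrow\sigma\nabla u^f\cdot\nabla u^f\dd x\quad\text{weakly on }\Ob.\label{eq:mainE}
\end{gather}
\end{subequations}
\end{theorem}

We prepare the proof with two lemmas. The limits being prescribed, we are free to extract subsequences. By Lemma~\ref{lem:tri}, it suffices to prove \eqref{eq:mainA} and \eqref{eq:mainu} for triangulated networks whose boundary nodes become dense. We assume this for now, and we write $u_n^f$ and $A_n$ for $u^f_{N_n}$ and $A_{N_n}$.

The edges of $N_n$ cut $\Omega$ into triangles and circular segments. The discrete stream function $v_n^f$ is constant on each of these faces, and is defined by
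\begin{equation}\label{eq:jump}
v_n^f(\text{left of }e)-v_n^f(\text{right of }e)=c_e\nabla_eu_n^f .
\end{equation}
These conditions are compatible, by Kirchhoff's law at the interior vertices. We normalize $v_n^f$ so that its trace $g_n^f$ on $\Gamma$ has mean zero. Then
\begin{equation}\label{eq:gradv}
\nabla v_n^f=\sum_ec_e(\nabla_eu_n^f)\,d_e^\perp\,\nu_e\ \text{ in }\Omega,\qquad\int_\Gamma\psi\dd g_n^f=Q_{N_n}(f,\psi).
\end{equation}
By the Cauchy-Schwarz inequality, $v_n^f$ is bounded in $BV(\Omega)$. Using also Lemma~\ref{lem:lip}, we extract a subsequence such that, for every trigonometric polynomial $f$,
$$
u_n^f\to\tilde u^f\ \text{ uniformly},\qquad v_n^f\to\tilde v^f\ \text{ in }L^1(\Omega)\text{ and on }\Omega_0 .
$$
Here $\tilde u^f$ is Lipschitz, and $\Omega_0\subset\Omega$ is a set of full measure, independent of $f$, which meets no edge of any $N_n$.

\begin{lemma}\label{lem:trace}
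For every $f\in C^\infty(\Gamma)$, we have $g_n^f\to v^f$ in $L^1(\Gamma)$.
\end{lemma}
\begin{proof}
Let $b_{x,y}$ be the primitive of $\delta_x-\delta_y$ on $\Gamma$ with mean zero. It depends continuously on $(x,y)$ in $L^1(\Gamma)$, and $\|b_{x,y}\|_{L^1}\leqslant C|x-y|$. By \eqref{eq:gradv},
$$
g_n^f=\iint\frac{f(x)-f(y)}{|x-y|^2}\,b_{x,y}\dd\rho_{N_n}(x,y).
$$
The integrand is a bounded function with values in $L^1(\Gamma)$, continuous off the diagonal. Along a subsequence, $\rho_{N_n}$ converges weakly to a measure that represents $\Lambda_\sigma$. By Proposition~\ref{prop:adm}, this measure does not charge the diagonal. Cutting off a neighborhood of the diagonal, we see that $g_n^f$ converges in norm. The limit has mean zero and derivative $\Lambda_\sigma(f,\cdot)$, so it is the trace of $v^f$.
\end{proof}

The next lemma is an argument principle. Its discrete part is the count of level lines that underlies the rectangle tilings of \cite{BSST}.

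\begin{lemma}\label{lem:arg}
For $p\in\Omega_0$ and every trigonometric polynomial $f$, we have $\tilde u^f(p)+i\tilde v^f(p)\in F^f(\Ob)$.
\end{lemma}
\begin{proof}
For $s\in\mathbb R^2$, let $f_s(\zeta):=f(\zeta)+s\cdot(\zeta-p)$. The number $a_n:=u_n^{f_s}(p)$ does not depend on $s$, and it tends to $a:=\tilde u^f(p)$. Since $\zeta-p\neq0$ on $\Gamma$, the transversality theorem shows that $a$ is a regular value of $f_s$ for almost every $s$. The assertion for $f_s$ passes to the limit as $s\to0$. We may therefore assume that $a$ is a regular value of $f$. Let $\zeta^1,\dots,\zeta^r$ be the points where $f=a$, and set $\beta^j:=v^f(\zeta^j)$ and $b:=\tilde v^f(p)$. If $b=\beta^j$ for some $j$, then $a+ib=F^f(\zeta^j)$. From now on we suppose that $b\neq\beta^j$ for all $j$.

We first move the level set away from the places where the traces are inaccurate. By Lemma~\ref{lem:trace}, $R_n:=\sum_{h\in\{f,x_1,x_2\}}|g_n^h-v^h|$ satisfies $\|R_n\|_{L^1(\Gamma)}\leqslant\varepsilon_n^2$ for some positive $\varepsilon_n\to0$. Call an arc between consecutive boundary nodes \emph{bad} if $R_n>\varepsilon_n$ on the whole arc. The bad arcs have total length at most $\varepsilon_n$. On the other arcs $R_n\to0$ uniformly, because $g_n^h$ is constant on each arc and $v^h$ is continuous.

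The parameters $|s|\leqslant1$ for which $f_s$ takes the value $a_n$ on a given arc of length $l$ lie in a strip of width $Cl$, where $C$ depends only on $f$ and $p$. Those for which $u_n^{f_s}$ equals $a_n$ at a given vertex lie on a line. We can thus choose $s_n\to0$ such that $f_{s_n}\neq a_n$ on the bad arcs and $u_n:=u_n^{f_{s_n}}$ differs from $a_n$ at all vertices. Set $v_n:=v_n^{f_{s_n}}$. Then $v_n(p)\to b$.

The level set $\{u_n=a_n\}$ is a disjoint union of polygonal lines that avoid the vertices. Orient them so that $\{u_n>a_n\}$ is on their right. By \eqref{eq:jump}, $v_n$ increases strictly each time such a line crosses an edge. So no line is closed, and each one enters and leaves the polygon through boundary edges. For large $n$, exactly $r$ boundary edges are crossed, one near each $\zeta^j$. The crossing is an exit if $\epsilon_j:=-\operatorname{sign}f'(\zeta^j)$ equals $1$, and an entrance otherwise. The corresponding arc is not bad, so the value $\beta_n^j$ of $v_n$ on the adjacent circular segment tends to $\beta^j$. For large $n$, we deduce that
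$$
\sum_{j:\ \beta^j>b}\epsilon_j=\sum_{j:\ \beta^j_n>v_n(p)}\epsilon_j .
$$
The right-hand side counts the lines whose entrance value is below $v_n(p)$ and whose exit value is above it. The line through $p$ is one of them. The left-hand side is the winding number of $F^f|_\Gamma$ around $a+ib$, computed from the crossings of the upward vertical ray. This winding number is therefore not zero, and $a+ib\in F^f(\Ob)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Fix $p\in\Omega_0$, and set $\ell(F^f+ic):=\tilde u^f(p)+i\tilde v^f(p)+ic$. By Lemma~\ref{lem:arg}, $\ell(F)\in F(\Ob)$ on a dense subspace of $\mathcal H_\sigma$. Hence $\ell$ is bounded and extends to $\mathcal H_\sigma$ with the same property. By Theorem~\ref{thm:GKZ}, it is the evaluation at a point $z_0$. The choices $f=x_1$ and $f=x_2$ give $U(z_0)=p$. We have shown that
$$
\tilde u^f=u^f\circ U^{-1},\qquad\tilde v^f=v^f\circ U^{-1}\qquad\text{almost everywhere.}
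$$
The first identity holds everywhere by continuity. It gives \eqref{eq:mainu} for trigonometric polynomials, and then for all $f$ by the maximum principle. The second one, with \eqref{eq:gradv} and \eqref{eq:vA}, gives for $\psi\in C_c^\infty(\Omega)$
$$
\int\psi\dd(A_n)_{ij}=\int v_n^{x_i}\dd\psi\wedge{\rm d}p_j\longrightarrow\int\psi\dd(A_\sigma)_{ij}.
$$
Moreover, $\tr A_n(\Ob)=Q_{N_n}(x_1)+Q_{N_n}(x_2)$ tends to $\tr A_\sigma(\Omega)$. No mass is therefore left on $\Gamma$, and \eqref{eq:mainA} follows.

We now return to arbitrary networks. Formula \eqref{eq:mainM} follows from \eqref{eq:mainA} and \eqref{eq:MAsigma}. By \eqref{eq:mainA} and Proposition~\ref{prop:direct},
\begin{equation}\label{eq:QA}
Q_{A_\sigma}=\Lambda_\sigma .
\end{equation}
Given $\varepsilon\in(0,1)$, we can thus choose a smooth $\varphi$ with trace $f$ such that $E_{A_\sigma}(\varphi,\varphi)-\Lambda_\sigma(f)<\varepsilon^2$. This difference is the energy of $\varphi\circ U-u^f$. It is also the limit of
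$$
E_{A_{N_n}}(\varphi,\varphi)-Q_{N_n}(f)=\sum_ec_e\int\big(\nabla\varphi\cdot d_e-\nabla_eu_{N_n}^f\big)^2\dd\nu_e .
$$
For large $n$, the images under $U$ of the two sides of \eqref{eq:mainE} are therefore within $C\varepsilon$, in total variation, of $\nabla\varphi\cdot A_{N_n}\nabla\varphi$ and $\nabla\varphi\cdot A_\sigma\nabla\varphi$. So \eqref{eq:mainE} follows from \eqref{eq:mainA}.
\end{proof}

An anisotropic conductivity can only be recovered up to a change of variables, and $A_\sigma$ is a canonical representative. If $\sigma$ is scalar, one application of the measurable Riemann mapping theorem restores the physical coordinates.

\begin{prop}\label{prop:phys}
Let $\sigma$ be scalar, let $\Phi$ be the potential of $A_\sigma$, and let $X:\Omega'\to\Omega$ be the inverse of $p\mapsto p+\nabla\Phi(p)$. There is a unique quasiconformal map $\Psi$ of $\Omega'$ onto $\Omega$ that has the same boundary values as $X$ and for which $D\Psi^TD\Psi$ is proportional to $DX(\Id-DX)$. Almost everywhere,
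$$
\sigma\circ\Psi=\left(\frac{\det(\Id-DX)}{\det DX}\right)^{1/2}.
$$
\end{prop}
\begin{proof}
The map $X$ is the gradient of the Legendre transform of $\Phi+|p|^2/2$. It is thus $1$-Lipschitz, and $DX$ is symmetric. Let $Y:=U+V$. Then $U=X\circ Y$, so $Y$ is a homeomorphism of $\Ob$ onto $\overline{\Omega'}$. By \eqref{eq:UV}, $\partial Y=(1+\sigma)\partial U$ and $\bar\partial Y=(1-\sigma)\bar\partial U$. Since $|\bar\partial U|\leqslant|\partial U|$, the map $Y$ is quasiconformal.

Set $\Psi:=Y^{-1}$. Then $X=U\circ\Psi$ and $\Id-X=V\circ\Psi$, and $U$ fixes $\Gamma$. The two formulas follow from the identities $DU^TDV=\sigma\det DU\,\Id$ and $\det DV=\sigma^2\det DU$. Two maps with the stated properties differ by a conformal automorphism of $\Omega$ that fixes $\Gamma$, so they coincide.
\end{proof}

\subsection{About stability}

By Proposition~\ref{prop:adm}, Theorem~\ref{thm:main} applies to every conductivity. Thus \eqref{eq:QA} always holds, and every $A_\sigma$ is a limit of tensors $A_N$. In the next statement, the competing medium $A$ may be a network or a conductivity with arbitrarily large contrast.

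\begin{theorem}\label{thm:stab}
\begin{enumerate}
\item The tensors $A_N$ are dense in $\mathcal M$, and the map $A\mapsto Q_A$ is continuous.
\item If $A\in\mathcal M$ and $Q_A=\Lambda_\sigma$ for a conductivity $\sigma$, then $A=A_\sigma$.
\item For all $K\geqslant1$ and $\varepsilon>0$, there is an integer $m$ with the following property. Let $K^{-1}\leqslant\sigma\leqslant K$ and $A\in\mathcal M$. If $|Q_A(f)-\Lambda_\sigma(f)|\leqslant m^{-1}\|f\|^2_{L^2}$ for all trigonometric polynomials $f$ of degree at most $m$, then $\mathsf d(A,A_\sigma)<\varepsilon$.
\end{enumerate}
\end{theorem}
\begin{proof}
1. Suppose first that $A(\Gamma)=0$. With a standard mollifier $\eta_t$, set
\begin{equation}\label{eq:moll}
\sigma_t(p):=(A*\eta_t)\big((1-2t)p\big)+t\,\Id .
\end{equation}
This conductivity is smooth and divergence free. Its harmonic coordinates are thus the identity, and $A_{\sigma_t}=\sigma_t\dd p$. By dominated convergence, $A_{\sigma_t}\to A$ as $t\to0$. So $A$ is a limit of tensors $A_{N_n}$, and by Lemma~\ref{lem:tri} the boundary nodes may be assumed to become dense.

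In general, we approximate the interior part of $A$ in this way. We then join the ends $\zeta,\zeta'$ of each half-open arc $I$ between consecutive boundary nodes by a new edge of conductance $\tr A(I)/|\zeta-\zeta'|^2$. This does not change $U_{N_n}$, and in the limit it adds the part of $A$ carried by $\Gamma$.

Now let $A_j\to A$, and fix $f$. By density and Proposition~\ref{prop:direct}, there are networks $N_j$ with $\mathsf d(A_{N_j},A_j)\to0$ and $Q_{N_j}(f)-Q_{A_j}(f)\to0$. The same proposition gives $Q_{N_j}(f)\to Q_A(f)$.

2. Choose networks with $A_{N_n}\to A$. Then $Q_{N_n}\to\Lambda_\sigma$, so $A_{N_n}\to A_\sigma$ by Theorem~\ref{thm:main}.

3. Otherwise, there is a counterexample $(\sigma_m,A_m)$ for each $m$. By the compactness theorem for $G$-convergence \cite{Spa}, we may assume that $\Lambda_{\sigma_m}\to\Lambda_\sigma$ for a conductivity $\sigma$. The masses of $A_m$ and $A_{\sigma_m}$ are bounded. By the first assertion, the form of any limit point of either sequence agrees with $\Lambda_\sigma$ on trigonometric polynomials, hence everywhere. By the second, both sequences tend to $A_\sigma$, a contradiction.
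\end{proof}

\section{Characterization of the data}\label{sec:char}

We first give the converse of the theorem of Ingerman and Morrow. It is a planar analogue of the existence part of Krein's theorem on strings \cite{KK}, in which convex functions of two variables replace mass distributions on a line.

\begin{theorem}\label{thm:closure}
For a quadratic form $Q$ on $C^\infty(\Gamma)$, the following assertions are equivalent:
\begin{enumerate}
\item $Q$ is admissible;
\item $Q$ is a limit of DtN maps of smooth scalar conductivities;
\item $Q=Q_A$ for some $A\in\mathcal M$.
\end{enumerate}
\end{theorem}
\begin{proof}
If $Q$ is admissible, it is a limit of forms $Q_{N_n}$. The masses of the $A_{N_n}$ are bounded, and any limit point $A$ satisfies $Q_A=Q$ by Proposition~\ref{prop:direct}. So the first assertion implies the third.

The tensors $A_N$ are dense in $\mathcal M$ and do not charge $\Gamma$. By \eqref{eq:moll}, the tensors $A_\sigma$ are dense as well. By continuity, every $Q_A$ is then a limit of forms $\Lambda_\sigma$, and Proposition~\ref{prop:adm} allows us to take $\sigma$ smooth and scalar. So the third assertion implies the second. Finally, a limit of admissible forms is admissible.
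\end{proof}

We now single out the DtN maps themselves. We write $\Lambda_1$ for the form of $\sigma=1$. Networks as in the statement can be computed from $Q$ by the procedure of the Appendix.

\begin{theorem}\label{thm:range}
Let $Q$ be admissible, and let $N_n$ be any networks with $Q_{N_n}\to Q$. Then $Q$ is the DtN map of a conductivity if and only if there is $C\geqslant1$ such that
\begin{itemize}
\item[\rm(a)] $Q\leqslant C\Lambda_1$;
\item[\rm(b)] a subsequence of $\MA(A_{N_n})$ converges vaguely in $\Omega$ to a measure lying between $C^{-1}{\rm d}p$ and $C\dd p$.
\end{itemize}
\end{theorem}
\begin{proof}
The conditions are necessary, by the Dirichlet principle and \eqref{eq:mainM}. Assume that they hold. Along a subsequence, $A_{N_n}\to A$, where $Q_A=Q$ and $C^{-1}{\rm d}p\leqslant\MA(A)\leqslant C\dd p$. We have $Q(f)\geqslant\int_\Gamma(f')^2\dd(\tr A)$. Taking $f=\cos m\theta$ and $f=\sin m\theta$ with $m\to\infty$, we deduce from (a) that $A(\Gamma)=0$. By \eqref{eq:QA}, it suffices to find $\sigma$ with $A_\sigma=A$.

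\emph{Step 1: an elliptic equation.} In dimension two, the bounds on $\MA(A)$ imply that the potential $\Phi$ is strictly convex and of class $C^1$ (Alexandrov's theorem, see \cite{Fig}). By De Philippis and Figalli \cite{DF}, it then belongs to $W^{2,1}_{\rm loc}(\Omega)$. Let $X:\Omega'\to\Omega$ be the inverse of the homeomorphism $p\mapsto p+\nabla\Phi(p)$. As before, $X$ is Lipschitz and $DX$ is symmetric, with eigenvalues $t_1,t_2\in[0,1]$. For Borel sets $E\subset\Omega'$, the area formula gives
$$
\int_E\det DX=|X(E)|,\qquad\int_E\det(\Id-DX)=\MA(A)(X(E)).
$$
Furthermore, $|E|$ is the value on $X(E)$ of the Monge-Amp\`ere measure of $\Phi+|p|^2/2$. This measure equals ${\rm d}p+\Delta\Phi+\MA(A)$, so it is absolutely continuous. It follows that $\det DX>0$ and $C^{-1}\leqslant\det(\Id-DX)/\det DX\leqslant C$ almost everywhere. Set
$$
\sigma':=DX^{-1}\cof(\Id-DX).
$$
This symmetric matrix has eigenvalues $(1-t_2)/t_1$ and $(1-t_1)/t_2$. They lie on the same side of $1$, and their product is in $[C^{-1},C]$. Hence $C^{-1}\leqslant\sigma'\leqslant C$.

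The pair $(X,\Id-X)$ satisfies \eqref{eq:UV} for $\sigma'$, so the components of $X$ solve the conductivity equation in $\Omega'$. As $\Id-X=\nabla\Phi\circ X$, the computation \eqref{eq:vA} shows that $X_\#(DX\sigma'DX^T{\rm d}y)=A$. Since $X$ is bounded and not constant, Liouville's theorem gives $\Omega'\neq\mathbb C$. Pulling back by a Riemann map, we obtain a conductivity $\sigma''$ on $\Omega$ and an orientation preserving homeomorphism $Z$ of $\Omega$, whose components are solutions for $\sigma''$, such that
\begin{equation}\label{eq:Z}
Z_\#(DZ\sigma''DZ^T{\rm d}x)=A .
\end{equation}
In particular, $Z\in H^1(\Omega)$.

\emph{Step 2: the boundary map.} By the Courant-Lebesgue lemma, each point of $\Gamma$ is cut off by arbitrarily small circular crosscuts with arbitrarily short images. The small side of such a crosscut is sent to the small side of its image, since the other side contains $Z(0)$. So $Z$ extends continuously to $\Ob$, and it induces a surjection $\beta:\Gamma\to\Gamma$. Each fiber $\beta^{-1}(\zeta)$ is connected, being the decreasing intersection of the closures of the connected sets $Z^{-1}(\Omega\cap B(\zeta,r))$.

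If $\varphi$ is smooth with trace $f$, then \eqref{eq:Z} gives $\int|\nabla(\varphi\circ Z)|^2\leqslant CE_A(\varphi,\varphi)$. With (a), we obtain $\Lambda_1(f\circ\beta)\leqslant C^2\Lambda_1(f)$. For disjoint closed arcs $I$ and $J$, let ${\rm cap}(I,J)$ be the infimum of $\Lambda_1(f)$ over the functions equal to $0$ on $I$ and to $1$ on $J$. This is the modulus of the corresponding quadrilateral, and we have shown that
$$
{\rm cap}(\beta^{-1}I,\beta^{-1}J)\leqslant C^2\,{\rm cap}(I,J).
$$
When $I$ shrinks to a point, the right-hand side tends to $0$. Hence the fibers are points, and $\beta$ is a homeomorphism. The same inequality for the conjugate quadrilateral gives the reverse bound. Thus $\beta$ is quasisymmetric, and by the Beurling-Ahlfors theorem it has a quasiconformal extension $\chi$ to $\Omega$ (see \cite{AIM}). Let $\sigma$ be the transform of $\sigma''$ by $\chi$. It is a conductivity, its harmonic coordinates are $Z\circ\chi^{-1}$, and $A_\sigma=A$ by \eqref{eq:Z}.
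\end{proof}

\begin{rem}
Condition {\rm(b)} cannot be dropped. Let $Q$ be the form of the perfectly conducting cavity $\{|z|<r\}$, as in \cite{MR}. It is the limit of $\Lambda_{\sigma_\alpha}$ as $\alpha\to\infty$, where $\sigma_\alpha=\alpha$ in the cavity and $\sigma_\alpha=1$ outside. So it is admissible, and it satisfies {\rm(a)} since it differs from $\Lambda_1$ by a smoothing operator. Outside the cavity, the maps $U$ and $V$ of $\sigma_\alpha$ tend to $(z\mp r^2/\bar z)/(1-r^2)$. If $A$ is a limit point of $A_{\sigma_\alpha}$, then $Q_A=Q$ and $\MA(A)$ has an atom of mass $4\pi r^2/(1-r^2)^2$ at the origin. By Theorem~\ref{thm:stab} and \eqref{eq:MAsigma}, $Q$ is not the DtN map of a conductivity.
\end{rem}

\section{Electrode measurements}\label{sec:alg}

Divide $\Gamma$ into $n$ equal open arcs $I_1,\dots,I_n$, of length $h=2\pi/n$ and with midpoints $\zeta_j=e^{i\theta_j}$. Choose electrode profiles $\chi_j\in C_c^\infty(I_j)$ with $\chi_j\geqslant0$. The reconstruction has four steps.
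\begin{enumerate}
\item Measure $M_{ij}:=\Lambda_\sigma(\chi_i,\chi_j)$ for $i\neq j$, and fill in the diagonal so that the rows sum to zero.
\item Compute a network $N_n$ with boundary nodes $\zeta_j$ and response matrix $M$. It exists by (N1) and \eqref{eq:minors}, and any choice will do.
\item Solve on $N_n$ the Dirichlet problems with data $x_1$ and $x_2$.
\item Form the measures $A_{N_n}$ and $\MA(A_{N_n})$.
\end{enumerate}
It remains to check the hypothesis of Theorem~\ref{thm:main}. The first case below covers measurements of the kind used in \cite{BDG}. The second one works for every conductivity.

\begin{prop}\label{prop:meas}
We have $Q_{N_n}\to\Lambda_\sigma$, and hence \eqref{eq:main}, in both of the following cases.
\begin{enumerate}
\item The measure $\rho$ of $\Lambda_\sigma$ has a bounded density that is continuous off the diagonal (as happens when $\sigma$ is smooth near $\Gamma$), and $\chi_j(\theta)=\chi((\theta-\theta_j)/h)$ for a fixed $\chi\in C_c^\infty(-\frac12,\frac12)$ with $\chi\geqslant0$ and $\int\chi=1$.
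\item The conductivity is arbitrary, $0\leqslant\chi_j\leqslant1$, $|\chi_j'|\leqslant Ce^{\sqrt n}$, and $\chi_j=1$ on $I_j$ except within distance $e^{-\sqrt n}$ of its ends.
\end{enumerate}
\end{prop}
\begin{proof}
By \eqref{eq:rho},
\begin{equation}\label{eq:sum}
Q_{N_n}(f)=\sum_{i\neq j}\iint\frac{(f(\zeta_i)-f(\zeta_j))^2}{|x-y|^2}\,\chi_i(x)\chi_j(y)\dd\rho(x,y).
\end{equation}
In the first case, every term is $O(h^2)$, and away from the diagonal \eqref{eq:sum} is a Riemann sum for \eqref{eq:rho}.

In the second case, $\Lambda_\sigma(\chi_j)\leqslant K\Lambda_1(\chi_j)\leqslant C\sqrt n$, so $|M_{ij}|\leqslant C\sqrt n$ for $i\neq j$. The pairs of adjacent arcs thus contribute $O(nh^2\sqrt n)=o(1)$. For the other pairs, the integrand is uniformly bounded. Let $G_n$ be the union of the $n$ arcs of length $2e^{-\sqrt n}$ centered at the ends of the $I_j$. Since $\rho$ is symmetric and does not charge the diagonal, it suffices to show that $\rho((G_n\cap I)\times J)\to0$ for any disjoint closed arcs $I$ and $J$. Take a smooth $\psi\geqslant0$ equal to $1$ on $J$ and to $0$ near $I$. Near $I$, we have the identity of measures
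$$
-{\rm d}v^\psi(x)=2\int_{y\in\Gamma}\frac{\psi(y)}{|x-y|^2}\dd\rho(x,y).
$$
As $v^\psi$ is H\"older continuous with some exponent $\alpha>0$, we obtain $\rho((G_n\cap I)\times J)\leqslant Cne^{-\alpha\sqrt n}\to0$.
\end{proof}

\appendix
\section{Appendix}

\begin{proof}[Proof of Proposition~\ref{prop:adm}]
We have already seen that a limit of forms $Q_N$ is admissible. Conversely, let $Q$ be admissible. Split $\rho$ into its off-diagonal part $\rho_0$ and its diagonal part $\rho_1$, which we regard as a measure on $\Gamma$. Fix $\delta\in(0,1)$. Remove from $\Gamma$ a set $G$ of $n$ equally spaced open arcs of length $2\pi\delta/n$. Averaging over rotations, we can place them so that $\rho(G\times\Gamma)\leqslant\delta\rho(\Gamma\times\Gamma)$. Let $I_j$ be the remaining closed arcs, let $\zeta_j$ be their midpoints, and set
$$
M_{ij}:=-2\iint_{I_i\times I_j}|x-y|^{-2}\dd\rho,\qquad i\neq j .
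$$
These numbers are limits of $Q(\chi_i,\chi_j)$, where the $\chi_j$ have disjoint supports and decrease to the indicator functions of the $I_j$. By \eqref{eq:minors} and (N1), they are the off-diagonal entries of the response matrix of a network. Its form is
$$
\sum_{i\neq j}\iint_{I_i\times I_j}\frac{(f(\zeta_i)-f(\zeta_j))^2}{|x-y|^2}\dd\rho_0(x,y).
$$
The integrand is bounded by $C_f\delta^{-2}$. By dominated convergence, this expression differs from the contribution of $\rho_0$ to $Q(f)$ by at most $C_f\delta+o(1)$ as $n\to\infty$. Now add between consecutive nodes an edge of conductance $\rho_1([\zeta_j,\zeta_{j+1}))/|\zeta_{j+1}-\zeta_j|^2$. In the limit, these edges contribute $\int(f')^2\dd\rho_1$. A diagonal argument with $\delta\to0$ gives networks whose forms tend to $Q$.

Let $\sigma$ be smooth and scalar. Its DtN map has a kernel $\mathsf k$ off the diagonal, with $0\leqslant-\mathsf k\leqslant C|x-y|^{-2}$, and the classical Douglas formula $\Lambda_\sigma(f)=-\frac12\iint\mathsf k(x,y)(f(x)-f(y))^2$ gives \eqref{eq:rho}. The theorem of Ingerman and Morrow \cite{IM} states that $(-1)^m\det(\mathsf k(x_a,y_b))>0$ whenever $x_1,\dots,x_m,y_m,\dots,y_1$ are distinct and in circular order. Integrating it gives \eqref{eq:minors}.

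A general conductivity is a $G$-limit of scalar ones \cite{MS}, and a scalar conductivity is the almost everywhere limit of smooth ones with the same bounds. In both cases the DtN forms converge, so $\Lambda_\sigma$ is admissible. Finally, if $\rho$ represents $\Lambda_\sigma$, then for all $m\geqslant1$
$$
m^2\rho_1(\Gamma)\leqslant\Lambda_\sigma(\cos m\theta)+\Lambda_\sigma(\sin m\theta)\leqslant2\pi Km,
$$
so that $\rho_1=0$.
\end{proof}

\begin{thebibliography}{99}
\small
\bibitem{AC} G. Alessandrini and E. Cabib, Determining the anisotropic traction state in a membrane by boundary measurements, \emph{Inverse Probl. Imaging} 1 (2007).
\bibitem{AN} G. Alessandrini and V. Nesi, Univalent $\sigma$-harmonic mappings, \emph{Arch. Ration. Mech. Anal.} 158 (2001).
\bibitem{AIM} K. Astala, T. Iwaniec and G. Martin, \emph{Elliptic Partial Differential Equations and Quasiconformal Mappings in the Plane}, Princeton University Press, 2009.
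\bibitem{ALP} K. Astala, M. Lassas and L. P\"aiv\"arinta, Calder\'on's inverse problem for anisotropic conductivity in the plane, \emph{Comm. Partial Differential Equations} 30 (2005).
\bibitem{AP} K. Astala and L. P\"aiv\"arinta, Calder\'on's inverse conductivity problem in the plane, \emph{Ann. of Math.} 163 (2006).
\bibitem{BCLR} M. Basok, D. Chelkak, B. Laslier and M. Russkikh, Harmonic functions on Tutte embeddings and linearized Monge-Amp\`ere equation, preprint, 2025.
\bibitem{BK} M. I. Belishev and D. V. Korikov, On characterization of Dirichlet-to-Neumann map of Riemannian surface with boundary, preprint, 2021.
\bibitem{BDG} L. Borcea, V. Druskin and F. Guevara Vasquez, Electrical impedance tomography with resistor networks, \emph{Inverse Problems} 24 (2008).
\bibitem{BDGM} L. Borcea, V. Druskin, F. Guevara Vasquez and A. V. Mamonov, Resistor network approaches to electrical impedance tomography, in \emph{Inverse Problems and Applications: Inside Out II}, Cambridge University Press, 2013.
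\bibitem{BDK} L. Borcea, V. Druskin and L. Knizhnerman, On the continuum limit of a discrete inverse spectral problem on optimal finite difference grids, \emph{Comm. Pure Appl. Math.} 58 (2005).
\bibitem{BSST} R. L. Brooks, C. A. B. Smith, A. H. Stone and W. T. Tutte, The dissection of rectangles into squares, \emph{Duke Math. J.} 7 (1940).
\bibitem{Cal} A. P. Calder\'on, On an inverse boundary value problem, in \emph{Seminar on Numerical Analysis and its Applications to Continuum Physics}, Rio de Janeiro, 1980.
\bibitem{CGV} Y. Colin de Verdi\`ere, I. Gitler and D. Vertigan, R\'eseaux \'electriques planaires II, \emph{Comment. Math. Helv.} 71 (1996).
\bibitem{CIM} E. B. Curtis, D. Ingerman and J. A. Morrow, Circular planar graphs and resistor networks, \emph{Linear Algebra Appl.} 283 (1998).
\bibitem{DF} G. De Philippis and A. Figalli, $W^{2,1}$ regularity for solutions of the Monge-Amp\`ere equation, \emph{Invent. Math.} 192 (2013).
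\bibitem{DDO} M. Desbrun, R. D. Donaldson and H. Owhadi, Discrete geometric structures in homogenization and inverse homogenization with application to EIT, preprint, 2009.
\bibitem{FKR} D. Faraco, Y. Kurylev and A. Ruiz, $G$-convergence, Dirichlet to Neumann maps and invisibility, \emph{J. Funct. Anal.} 267 (2014).
\bibitem{Fig} A. Figalli, \emph{The Monge-Amp\`ere Equation and Its Applications}, European Mathematical Society, 2017.
\bibitem{Flo} M. S. Floater, One-to-one piecewise linear mappings over triangulations, \emph{Math. Comp.} 72 (2003).
\bibitem{Gle} A. M. Gleason, A characterization of maximal ideals, \emph{J. Analyse Math.} 19 (1967).
\bibitem{Ing} D. Ingerman, Discrete and continuous Dirichlet-to-Neumann maps in the layered case, \emph{SIAM J. Math. Anal.} 31 (2000).
\bibitem{IM} D. Ingerman and J. A. Morrow, On a characterization of the kernel of the Dirichlet-to-Neumann map for a planar region, \emph{SIAM J. Math. Anal.} 29 (1998).
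\bibitem{KK} I. S. Kac and M. G. Krein, On the spectral functions of the string, \emph{Amer. Math. Soc. Transl. Ser. 2} 103 (1974).
\bibitem{KZ} J.-P. Kahane and W. \.Zelazko, A characterization of maximal ideals in commutative Banach algebras, \emph{Studia Math.} 29 (1968).
\bibitem{MS} A. Marino and S. Spagnolo, Un tipo di approssimazione dell'operatore $\sum D_i(a_{ij}D_j)$ con operatori $\sum D_j(\beta D_j)$, \emph{Ann. Scuola Norm. Sup. Pisa} 23 (1969).
\bibitem{Mey} N. G. Meyers, An $L^p$-estimate for the gradient of solutions of second order elliptic divergence equations, \emph{Ann. Scuola Norm. Sup. Pisa} 17 (1963).
\bibitem{MR} A. Munnier and K. Ramdani, Conformal mapping for cavity inverse problem: an explicit reconstruction formula, arXiv:1509.02693, 2015.
\bibitem{Nov} R. G. Novikov, Multidimensional inverse spectral problem for the equation $-\Delta\psi+(v(x)-Eu(x))\psi=0$, \emph{Funct. Anal. Appl.} 22 (1988).
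\bibitem{OAI} OpenAI, Nonuniqueness for bounded measurable scalar conductivities in three dimensions, preprint, September 2026.
\bibitem{Sha} V. A. Sharafutdinov, The geometric problem of electrical impedance tomography in the disk, \emph{Siberian Math. J.} 52 (2011).
\bibitem{Spa} S. Spagnolo, Sulla convergenza di soluzioni di equazioni paraboliche ed ellittiche, \emph{Ann. Scuola Norm. Sup. Pisa} 22 (1968).
\bibitem{Tut} W. T. Tutte, How to draw a graph, \emph{Proc. London Math. Soc.} 13 (1963).
\end{thebibliography}

\end{document}
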